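# ℓ₀ minimization is NP-hard to approximate within $N^{1-\varepsilon}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $\varepsilon>0$, it is NP-hard to distinguish real linear systems in $N$ unknowns that have a solution with $N^{\varepsilon}$ nonzero entries from those whose solutions all have at least $N^{1-\varepsilon}$. This determines the approximability exponent of ℓ₀ minimization, of ℓ₀-regularized least squares, and of its exact capped-ℓ₁ relaxation. We also prove the condition-number conjecture of Axiotis and Sviridenko assuming only P ≠ NP.

## 1. Introduction

Li, Bian and Toh [1] study sparse group ℓ₀ problems whose basic case is
$$\min_{x\in\Omega}\ f(x)+\lambda\|x\|_0, \tag{1}$$
with $f$ convex and $\Omega\subseteq\mathbb R^N$ a box. They show that, for small $\nu$, replacing $\|x\|_0$ by the capped-ℓ₁ penalty $\sum_i\min(|x_i|/\nu,1)$ preserves the global minimizers. Their algorithms find local minimizers. We ask how close to the *global* optimum any efficient algorithm can get.

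A factor $N$ is trivial for $f\ge0$: take the better of $0$ and a minimizer of $f$. We show that this is essentially optimal, even for unconstrained least squares.

### Previous results

**Dependence on dimension.** Sparse least squares is NP-hard [2], also with concave penalties [6]. Arora, Babai, Stern and Sweedyk [3] and Amaldi and Kann [4] ruled out the factor $2^{\log^{1-\varepsilon}N}$ unless NP has quasipolynomial algorithms. Foster, Karloff and Thaler [5] extended this to approximate solutions. They obtained factors $N^{\Omega(1)}$ under a form of the Projection Games Conjecture. See [7] for the related sparsest null vector problem.

To my knowledge, all factors previously known for real ℓ₀ minimization under P ≠ NP are $N^{o(1)}$. Over finite fields, Song recently obtained $N^{1-\varepsilon}$ for the nearest codeword problem (see [8]). That statement does not imply the real one, since a solution modulo $p$ need not be a real solution.

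**Dependence on conditioning.** Axiotis and Sviridenko [9] match the best $k$-sparse objective value, up to any additive error, using $O(\kappa k)$ nonzeros. Here $\kappa$ is the restricted condition number. They conjectured that $O(\kappa^{1-\gamma}k)$ is impossible in polynomial time for every $\gamma>0$. Lin, Mirrokni and Woodruff [10] proved this under the Small-Set Expansion Hypothesis.

### New results

All our reductions are deterministic.

**Theorem 1.** For every $\varepsilon>0$, a polynomial-time algorithm maps a 3CNF formula to $A\in\{0,\pm1\}^{N\times N}$ and $b\in\{0,1\}^N$ such that:

- If the formula is satisfiable, then $Ax=b$ for some $x\in\{0,1\}^N$ with $\|x\|_0\le N^{\varepsilon}$.
- Otherwise, over every field, and in particular over $\mathbb R$, every solution of $Ax=b$ has $\|x\|_0\ge N^{1-\varepsilon}$.

**Corollary 2.** For every $\varepsilon>0$, the following problems are NP-hard to approximate within $N^{1-\varepsilon}$.

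1. $\min\{\|x\|_0: Ax=b,\ x\in\mathbb R^N\}$.
2. Problem (1) with $f(x)=\|Ax-b\|_2^2$, and its capped-ℓ₁ relaxation, on $\mathbb R^N$ or any box containing $[0,1]^N$.
3. Unconstrained ℓ₀-regularized logistic regression with $N$ features.
4. Minimizing the number of violated equations among $N$ real linear equations.

**Theorem 3.** There is $c>0$ such that the following holds for every sufficiently large fixed $\kappa$. Given an integer $k$ and a least-squares objective $f$ whose Hessian has condition number at most $\kappa$, it is NP-hard to distinguish these cases:

- Some $x$ has $\|x\|_0=k$ and $f(x)=k$.
- Every $x$ with $f(x)\le2k$ has $\|x\|_0\ge ck\kappa/\log^2\kappa$. Moreover, every $x$ has $f(x)+\|x\|_0\ge ck\sqrt\kappa/\log\kappa$.

Restricted condition numbers never exceed the full one. So Theorem 3 proves the conjecture of [9] under P ≠ NP, or under NP ⊄ BPP for randomized algorithms. Both of its bounds are optimal up to the logarithms, by [9] and the remark in Section 7.

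In Corollary 2, $\lambda$ or the data may be exponentially small, though of polynomial bit length, so we do not claim strong NP-hardness for items 2 and 3. The data in Theorem 3 are integers of size $O(\sqrt\kappa)$.

### Method

The proof of Theorem 1 is self-contained. Following Dinur, Kindler, Raz and Safra [11], we work with signed combinations of assignments and shorten the labels over $O(\log\log n)$ rounds. Our consistency test is a relative of the Raz–Safra plane test [12].

Separating $L$ assignments by ordinary polynomial evaluation costs a factor $L^{\Omega(1)}$ per round, which prevents a polynomial gap. We evaluate $r$ derivatives instead, using the expansion of multiplicity codes found by Kalev and Ta-Shma [13]. This separates only most of the assignments, but a peeling argument still gives exact decoding. The dependence on $L$ drops to $L^{2/r}$ per round, and these exponents have an arbitrarily small sum. A final amplification, which adapts the hash length to the size of the support, gives the exponent $1-\varepsilon$.

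## 2. Hashing with derivatives

Fix an arbitrary coefficient field $\mathbb K$. A *measure* on a finite set is a function $\mu$ from that set to $\mathbb K$. Its *atoms* are the points where it is nonzero, and $\mu(a)$ is the *mass* of the atom $a$. Its *weight* $|\mu|$ is the number of atoms. Its pushforward under a map $\varphi$ is
$$\varphi_*\mu(u)=\sum_{\varphi(a)=u}\mu(a).$$
Masses can cancel in a pushforward, and this is the main difficulty.

Let $\mathbb F=\mathbb F_p$ be a prime field, unrelated to $\mathbb K$. Let $W\neq0$ be a finite-dimensional $\mathbb F$-vector space. Identify $f\in W^d$ with the polynomial $\sum_{j<d}f_jX^j$. For $x\in\mathbb F$, its *jet* of order $r$ is
$$J_xf=(f(x),f'(x),\dots,f^{(r-1)}(x)).$$
For positive integers $d,r,L$, put
$$h=\lceil(3L)^{1/r}\rceil,\qquad D=D(d,r,L)=2drh.$$

The next lemma and its proof are adapted from [13].

**Lemma 4.** Let $S\subseteq\mathbb F$ have size $q\ge D$. Every $P\subseteq W^d$ with $|P|\le L$ satisfies
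$$\sum_{x\in S}|J_x(P)|\ge(q-D)|P|.$$

*Proof.* Identify $W$ with an extension field of $\mathbb F$. Note that $p\ge D>\max(d,h)$.

Consider polynomials $Q\in W[X,Y_0,\dots,Y_{r-1}]$ of degree less than $drh$ in $X$ and less than $h$ in each $Y_j$. For $f\in W^d$, the polynomial $Q[f]=Q(X,f,\dots,f^{(r-1)})$ has degree less than $D$. Since $Q$ has $drh\cdot h^r>DL$ coefficients, some $Q_0\ne0$ satisfies $Q_0[f]=0$ for all $f\in P$.

While $Q_i$ involves a $Y$-variable, let $Q_{i+1}$ be its derivative in the $Y$-variable of highest index that occurs. This derivative is nonzero because $h<p$. The sequence ends with a nonzero polynomial in $X$ alone.

For $f\in P$, let $i(f)\ge1$ be the least $i$ with $Q_i[f]\ne0$. Call $f$ *regular at $x$* if $Q_{i(f)}[f](x)\ne0$. Each $f$ is regular at all but at most $D$ points. It therefore suffices to show that $J_x$ is injective on the elements regular at $x$.

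Suppose $f\ne g$ are regular at $x$ and $J_xf=J_xg$. Then $Q_i[f](x)=Q_i[g](x)$ for all $i$, so $i(f)=i(g)=:i$. Let $Y_t$ be the highest variable in $Q_{i-1}$. Taking divided differences,
$$0=Q_{i-1}[f]-Q_{i-1}[g]=\sum_{j\le t}B_j(X)\,(f-g)^{(j)}$$
for polynomials $B_j$ with $B_t(x)=Q_i[f](x)\ne0$. Let $e$ be the order of vanishing of $f-g$ at $x$, so that $t<r\le e<d<p$. The term $j=t$ vanishes to order exactly $e-t$, and all other terms vanish to higher order. This is a contradiction. ∎

Say that $a\in P$ *collides* under a map $\varphi$ if another element of $P$ has the same image. At most $2(|P|-|\varphi(P)|)$ elements collide. An atom that does not collide survives in the pushforward. Hence, in the setting of Lemma 4,
$$|\mu|\le L\quad\Longrightarrow\quad |(J_x)_*\mu|\ge(1-2D/q)|\mu|\ \text{ for some }x\in S. \tag{2}$$

## 3. Gluing sparse measures

Let $S\subseteq\mathbb F$ have size $q=10^4dD$. For $x\in S$, let $G_x:\mathbb F^d\to\mathbb F^g$ be a linear map whose first $r$ coordinates are $J_x$. Write $G_x^{(i)}$ for this map applied along axis $i$ of a three-dimensional array. Maps along different axes commute.

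A *plane* is a pair $(i,x)\in\{1,2,3\}\times S$. We think of it as the set of points of $S^3$ with $i$-th coordinate $x$. The *view* of $U\in W^{d\times d\times d}$ on this plane is $G_x^{(i)}U$.

Suppose each plane carries a measure $\mu_{i,x}$ on arrays of the shape of its views. The family is *consistent* if
$$(G_y^{(j)})_*\mu_{i,x}=(G_x^{(i)})_*\mu_{j,y}\qquad(i\ne j,\ x,y\in S). \tag{3}$$

**Lemma 5.** For every consistent family of total weight $\omega\le L$, there is a measure $\sigma$ on $W^{d\times d\times d}$ with $|\sigma|\le\omega$ and $\mu_{i,x}=(G_x^{(i)})_*\sigma$ for all $i,x$.

*Proof.* Assume $\omega>0$. We will find an array $U$ and a scalar $c\neq0$ such that, on at least $1.92q$ of the $3q$ planes, the view of $U$ is an atom of mass $c$. Subtracting mass $c$ at the view of $U$ on every plane preserves consistency. It changes the total weight by at most $-1.92q+1.08q<0$. The lemma then follows by induction on $\omega$.

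**Step 1: triangles.** Let $\xi\in S^3$. An atom on a plane through $\xi$ has an *image at $\xi$*, obtained by applying the maps for the other two coordinates of $\xi$. By (3), the three planes through $\xi$ have the same pushforward at $\xi$.

Group the atoms of these three planes by their image at $\xi$. Call a group a *triangle* if it has exactly one atom from each plane. Triangles have three properties.

(a) *The three atoms have the same mass.* Each mass is the value of the common pushforward at their image.

(b) *Any two of the atoms agree*: if $u$ is on $(i,x)$ and $v$ is on $(j,y)$, then $G_y^{(j)}u=G_x^{(i)}v$. Indeed, $u$ does not collide at $\xi$, so it does not collide under $G_y^{(j)}$. By (3), some atom $v'$ on $(j,y)$ has $G_x^{(i)}v'=G_y^{(j)}u$. This atom is in the same group, so $v'=v$.

(c) *If two triangles contain $u$ and both have an atom on another plane $\Pi$, that atom is the same in both.* By (b), both candidates agree with $u$. So both have the same image as $u$ at the point of the first triangle, and they coincide.

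**Step 2: counting.** A *flag* is an atom together with a point of its plane. There are $q^2\omega$ flags. A flag is *clean* if its atom lies in a triangle at its point.

Consider a plane with atom set $P$. Apply Lemma 4 along each of the two remaining axes. The sizes of the images of $P$ at the $q^2$ points then sum to at least $(q-D)^2|P|$. So at most $4Dq|P|$ flags of this plane have an atom that collides within $P$ at their point.

A group with no colliding atom has nonzero pushforward mass, so it is a triangle. Every other group has at least two colliding atoms and at most two noncolliding ones. Hence the number of unclean flags is at most
$$8Dq\omega=\frac{q^2\omega}{1250d}.$$

Call an atom *good* if it has at most $q^2/(100d)$ unclean flags. At most $0.08\omega$ atoms are not good, and each lies in at most $q^2$ triangles. There are at least $0.33q^2\omega$ triangles. So at least $q^2\omega/4$ triangles consist of good atoms.

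Classify these triangles by their atom in direction 2 and the third coordinate of their point. There are at most $q\omega$ classes, so one class has at least $q/4$ members. By (c), we obtain good atoms $u$ on a plane $(2,y)$ and $v$ on a plane $(3,z)$, and triangles $(w_x,u,v)$ at $(x,y,z)$ for at least $q/4$ values of $x$. Let $c$ be the common mass of $u$ and $v$.

**Step 3: interpolation.** Together, $u$ and $v$ have at most $q^2/(50d)$ unclean flags. Among the values $x$ just found, choose the $d$ that occur least often as first coordinates of these flags. Call this set $S_0$. At most
$$d\cdot\frac4q\cdot\frac{q^2}{50d}=0.08q$$
of the unclean flags of $u$ and $v$ have first coordinate in $S_0$.

The first coordinate of $G_x$ is evaluation at $x$. By interpolation along axis 1, there is an array $U$ whose evaluation at each $x\in S_0$ is the first slice of $w_x$.

Take $y'$ such that the flag $(v,(x,y',z))$ is clean for every $x\in S_0$. By (c), the corresponding triangles are $(w_x,u',v)$ for a single atom $u'$ on $(2,y')$. By (a), $u'$ has mass $c$. By (b), $u'$ and $G_{y'}^{(2)}U$ have the same evaluation along axis 1 at the $d$ points of $S_0$. Therefore $u'=G_{y'}^{(2)}U$.

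The same argument applies to $(3,z')$ when all flags $(u,(x,y,z'))$ with $x\in S_0$ are clean. At most $0.08q$ of the $2q$ planes in directions 2 and 3 are excluded. This leaves the required $1.92q$ planes. ∎

## 4. A polynomial gap

A *program of size $m$* over $\mathbb F$ has at most $m$ inputs, at most $m$ gates and at most $m$ outputs. Each gate applies an arbitrary function $\mathbb F^2\to\mathbb F$, given by its table, to inputs or earlier gates. Each output is an input or a gate.

An *$m$-system* consists of nodes $v$ with label sets $\mathbb F^{n_v}$, and equations
$$\varphi_*\mu_v=\psi_*\mu_{v'}$$
in unknown measures $\mu_v$ on the label sets. Here $\varphi$ and $\psi$ are programs of size $m$ with equally many outputs. Every node occurs in some equation.

The system is *satisfiable* if there are labels $a_v$ with $\varphi(a_v)=\psi(a_{v'})$ in every equation. Unit masses at these labels then solve it. The system is *$L$-sound* if, over every field $\mathbb K$, its only solution of total weight at most $L$ is zero.

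If a program computes $\chi:\mathbb F^{n_v}\to\{0,1\}$, one equation can force $\mu_v$ to be supported on $\{\chi=1\}$. Take $v'=v$ and
$$\varphi(a)=(a,\chi(a)),\qquad\psi(a)=(a,1). \tag{4}$$

**Lemma 6.** Suppose $d^3\ge m$ and $q=10^4dD(d,r,L)\le p$. An $m$-system with $s$ equations can be transformed, in time polynomial in $s$ and $p$, into a $4(r+3)^2d^2$-system with at most $40d^3q^2s$ equations. The transformation preserves satisfiability and $L$-soundness.

*Proof.* Fix $S\subseteq\mathbb F$ of size $q$, and let $W=\mathbb F^3$.

Each equation has two *sides* $e=(v,\varphi)$. For a label $a$ of $v$, its *trace* $T_e(a)\in W^{d\times d\times d}$ has three layers. They list the inputs, the gate values and the outputs of $\varphi$ on $a$, each in a fixed order and padded with zeros.

The set of traces is defined by at most $3d^3$ *checks*. Each check says that one entry is a prescribed function of at most two others. Distinguish one check $\gamma_e$ for each side $e$.

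For a check $\gamma$, let $I_\gamma$ be the set of first indices of the entries it involves, so $|I_\gamma|\le3$. Put
$$G_{\gamma,x}f=\bigl(J_xf,\ (f_j)_{j\in I_\gamma}\bigr).$$
The view $G^{(1)}_{\gamma,x}U$ contains the entries needed to evaluate $\gamma$. It also contains $J_x^{(1)}U$, which we call its *jet part*.

For every pair $(e,\gamma)$, create $3q$ nodes, one per plane, as in Section 3 with the maps $G_{\gamma,x}$. Impose the following equations, where $x$ ranges over $S$.

1. Each family $(e,\gamma)$ satisfies (3).
2. On plane $(1,x)$, the measure of family $(e,\gamma)$ is supported on labels that pass $\gamma$. This uses (4).
3. On plane $(1,x)$, the families $(e,\gamma)$ and $(e,\gamma_e)$ have the same pushforward to the jet part.
4. List the sides at each old node. For consecutive sides $e,e'$, the families $(e,\gamma_e)$ and $(e',\gamma_{e'})$ have, on plane $(1,x)$, the same pushforward to the input layer of the jet part.
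5. For the two sides $e,e'$ of an old equation, the same holds for the output layer.

There are at most $2s\cdot3d^3(3q^2+2q)+3sq\le40d^3q^2s$ equations. Applying $G_{\gamma,y}$ along a second axis takes at most $3(r+3)^2d^2$ gates. The other programs are coordinate projections with at most two gates added. This gives the size bounds.

If the old system is satisfiable, the views of the traces of satisfying labels satisfy the new system.

For soundness, take a new solution of weight at most $L$. By Lemma 5, each family comes from a measure $\sigma_{e,\gamma}$, and $\sum_{e,\gamma}|\sigma_{e,\gamma}|\le L$. By (2), a measure of weight at most $L$ is zero if all its pushforwards under the maps $J_x^{(1)}$ vanish. We apply this fact repeatedly.

- By item 2, it applies to the restriction of $\sigma_{e,\gamma}$ to the arrays that fail $\gamma$. So that restriction is zero.
- By item 3, $\sigma_{e,\gamma}=\sigma_e$ is independent of $\gamma$. Hence $\sigma_e$ is supported on traces.
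- By item 4, all sides $e$ at a node $v$ have the same input marginal $\mu_v$. A trace is determined by its input, so $\sigma_e=(T_e)_*\mu_v$.
- By item 5, the measures $\mu_v$ solve the old system.

The $\mu_v$ have total weight at most $L$, so they vanish if the old system is $L$-sound. Then every $\sigma_e$ vanishes, and so does the new solution. ∎

**Proposition 7.** For every integer $\beta\ge3$ there is an integer $M\ge\beta$ with the following property. From a 3CNF formula one can compute in polynomial time a prime $p$ and an $M$-system over $\mathbb F_p$ with at most $p/2$ equations and $p$ nodes. The prime exceeds the length of the formula and is polynomially bounded in it. The system is satisfiable if the formula is, and $p^\beta$-sound otherwise.

*Proof.* Read nonzero field elements as "true", and apply (4) with $\chi$ the value of the formula. This gives an $n$-system with one node and one equation, where $n$ is at least the length of the formula and linear in it. If the formula is unsatisfiable, its only solution is zero.

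Choose a prime $p\in[4n^{40},8n^{40}]$ and put $L=p^\beta$. Set $m_i=n^{(4/5)^i}$. While $m_i>M$, apply Lemma 6 with
$$d=\lceil m_i^{1/3}\rceil,\qquad r=r_i=\lceil m_i^{1/30}\rceil.$$
If $M$ is large enough, then
$$4(r+3)^2d^2\le m_{i+1},\qquad q\le m_iL^{1/r_i},\qquad 40d^3q^2\le m_i^4L^{2/r_i}.$$
Reading the rounds backwards, and increasing $M$ if necessary,
$$\sum_i\frac1{r_i}\le\sum_{j\ge0}M^{-(5/4)^j/30}\le\frac1{4\beta}.$$
Thus $q\le np^{1/4}\le p$ in every round, as Lemma 6 requires. Since $\prod_im_i\le n^5$, the number of equations never exceeds $n^{20}p^{1/2}\le p/2$. Each equation involves at most two nodes. ∎

## 5. Proof of Theorem 1

Choose $\beta\ge3$ with $7/(\beta+4)\le\varepsilon$, and apply Proposition 7. By padding the formula, we may assume that $p$ is large in terms of $M$. Put $Z=p^{M+1}$.

Write out the $M$-system as a homogeneous linear system in the unknowns $\mu_v(a)$. It has at most $Z$ unknowns, at most $Z/2$ rows, and coefficients in $\{0,\pm1\}$. Call a copy of it a *block*. The *total* of a block is $\sum_a\mu_{v_0}(a)$, for a fixed node $v_0$.

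Pad labels with zeros so that they lie in $\mathbb F^M$. A *probe* is a triple $(v,r,x)$, where $v$ is a node, $\beta\le r\le M+1$ and $x\in\mathbb F$. Its *outcome* is the measure $(J_x)_*\mu_v$ on $\mathbb F^r$, using jets of order $r$. There are at most $p^3/2$ probes.

**Claim.** If the formula is unsatisfiable, every nonzero solution of a block has a probe $(v,r,x)$ whose outcome has at least $p^{r-2}$ atoms.

*Proof.* By soundness, some node has $p^{\beta-1}<|\mu_v|\le p^M$. Choose $r$ with
$$2p^{r-2}\le|\mu_v|<2p^{r-1}.$$
Then $\beta\le r\le M+1$. Also
$$D(M,r,2p^{r-1})=O_M\bigl(p^{1-1/(M+1)}\bigr)\le p/4.$$
Apply (2) with $S=\mathbb F$. ∎

**Construction.** Build a tree of blocks, each with an integer *budget*.

- The root has budget $\beta(M+1)$. We require its total to equal $1$.
- A block with budget $B\le M$ is a leaf.
- A block with budget $B>M$ has a child for every probe $(v,r,x)$ and every $u\in\mathbb F^r$. The child has budget $B-r$. We require its total to equal the value at $u$ of the outcome of that probe on the parent.

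Let $Ax=b$ consist of the equations of all blocks and these requirements.

**Size.** The depth is at most $M+1$. So at most $\sum_{j\le M+1}(p^3/2)^j\le Z^3$ probe sequences occur along paths from the root. The orders $r$ in one sequence sum to at most $\beta(M+1)$, so each sequence accounts for at most $Z^\beta$ blocks. After adding zero rows and columns, $A$ is $N\times N$ with
$$N=Z^{\beta+4}.$$
This is polynomial in the length of the formula.

**Satisfiable case.** Fix satisfying labels $a_v$. Declare the root active. For an active block and a probe $(v,r,x)$, declare the child with $u=J_xa_v$ active. Put unit masses at the labels $a_v$ in every active block, and zeros elsewhere. This solves $Ax=b$. There is one active block per probe sequence, so
$$\|x\|_0\le pZ^3\le Z^4\le N^\varepsilon.$$

**Unsatisfiable case.** Take any solution. We show by induction that a nonzero block with budget $B$ has at least $p^{(1-2/\beta)(B-M)}$ nonzero leaves in its subtree.

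For a leaf, this bound is at most $1$. Otherwise the Claim gives some $r\ge\beta$ and at least $p^{r-2}\ge p^{(1-2/\beta)r}$ children that have budget $B-r$ and nonzero total. Applying the induction hypothesis to them gives the bound.

The root has total $1$, so it is nonzero. Therefore
$$\|x\|_0\ge Z^{(1-2/\beta)(\beta-1)}\ge Z^{\beta-3}\ge N^{1-\varepsilon}.\qquad∎$$

## 6. Proof of Corollary 2

Use the instances of Theorem 1, with $N$ large. Since $\varepsilon$ is arbitrary, gaps of order $N^{1-2\varepsilon}$ suffice.

**Items 1 and 4.** Gaussian elimination detects infeasibility, so we may assume that $Ax=b$ is feasible. Item 1 is then immediate. For item 4, parametrize the solutions as $x=x^0+Bz$. A vector $z$ violates exactly $\|x\|_0$ of the $N$ equations $Bz=-x^0$.

**Item 2.** In the unsatisfiable case,
$$\|x\|_0<N^{1-\varepsilon}\quad\Longrightarrow\quad\|Ax-b\|_2^2\ge N^{-N}. \tag{5}$$
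To see this, let $C$ be a maximal independent set of the columns used by $x$. Theorem 1 shows that $b$ is outside their span. Its squared distance from the span is $\det\operatorname{Gram}(C,b)/\det\operatorname{Gram}(C)$. The numerator is a positive integer. The denominator is at most $N^N$ by Hadamard's inequality.

Take $\lambda=N^{-N-1}/4$. The optimum of (1) is at most $\lambda N^\varepsilon$ in the satisfiable case. By (5), it is at least $\lambda N^{1-\varepsilon}$ otherwise.

The same bounds hold for the capped-ℓ₁ penalty with any $0<\nu\le N^{-N}$. The upper bound is clear. For the lower bound, suppose that fewer than $N^{1-\varepsilon}$ entries of $x$ have magnitude at least $\nu$. Setting the others to zero changes $Ax$ by at most $N^{3/2}\nu\le N^{-N/2}/2$. So (5) gives $\|Ax-b\|_2^2\ge N^{-N}/4=\lambda N$.

**Item 3.** Add a variable $x_0$, and consider the linear forms
$$x_0,\qquad N^{-N}x_0\pm(Ax-x_0b)_j\quad(1\le j\le N).$$
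Let the loss be the sum of $\log(1+e^{-t})$ over these forms $t$, and take $\lambda=1/(2N)$. In the satisfiable case, large multiples of $(1,x)$ show that the infimum is at most $\lambda(N^\varepsilon+1)$.

In the unsatisfiable case, a nonpositive form costs at least $\log2>\lambda N$. If all forms are positive, then $\|Ax/x_0-b\|_2^2<N^{-N}$, and (5) gives $\|x\|_0\ge N^{1-\varepsilon}$. Either way the objective is at least $\lambda N^{1-\varepsilon}$. ∎

## 7. Proof of Theorem 3

We use two standard facts.

- There is $\delta\in(0,1)$ for which it is NP-hard to distinguish satisfiable 3CNF formulas from those in which every assignment violates at least a $\delta$ fraction of the clauses. This holds with three distinct variables per clause and five occurrences per variable [14]. Call the second case the NO case.
- Bounded-degree expanders can be constructed in polynomial time on any number of vertices [15]. By summing edge expansion over level sets, any reals $t_v$ with median $t$ satisfy $\sum_v|t_v-t|=O\bigl(\sum_{vv'\text{ edge}}|t_v-t_{v'}|\bigr)$.

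Let $V$ be the set of clauses, and fix an expander on $V$. A *unit* has inputs $s_v$ and variables $y(v,\alpha)$, where $\alpha\in[7]$ indexes the satisfying assignments of clause $v$. Write $t_v=\sum_\alpha y(v,\alpha)$. The equations of a unit are:

- $t_v=s_v$ for every $v$;
- $t_v=t_{v'}$ for every expander edge;
- $\sum_{\alpha(z)=1}y(v,\alpha)=\sum_{\alpha(z)=1}y(v',\alpha)$ whenever $v$ and $v'$ share a variable $z$.

Let $\Psi$ be the class of concave, nondecreasing, 1-Lipschitz functions on $[0,\infty)$ that vanish at $0$. This class is preserved by the operator
$$T\psi(t)=(1-\delta)\psi(t)+\delta\cdot\tfrac43\psi(\tfrac34t).$$

**Lemma 8.** In the NO case, let real vectors $s,y$ have ℓ₁ residual $\rho$ in the equations of a unit. There is an absolute constant $C$ such that, for every $\psi\in\Psi$,
$$\sum_vT\psi(|s_v|)\le\sum_{v,\alpha}\psi(|y(v,\alpha)|)+C\rho.$$

*Proof.* By expansion, we can change $s$ and $y$ by $O(\rho)$ in ℓ₁ so that all $s_v$ and $t_v$ equal one number $t$. Both sums and the residual change by $O(\rho)$. So assume this holds. The case $t=0$ is trivial, and by symmetry we take $t>0$.

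Call $v$ *decided* if some $\alpha_v$ has $\sum_{\alpha\ne\alpha_v}|y(v,\alpha)|<t/4$. Two decided clauses whose assignments disagree contribute more than $t/2$ to the residual. After deleting at most $2\rho/t$ decided clauses, the remaining ones agree, so they can be satisfied simultaneously. Hence at least $\delta|V|-2\rho/t$ clauses are undecided.

By subadditivity, every clause contributes at least $\psi(t)$ to the sum on the right. An undecided clause has $\sum_\alpha\min(|y(v,\alpha)|,\tfrac34t)\ge t$. By concavity it contributes at least $\tfrac43\psi(\tfrac34t)$. The difference $\tfrac43\psi(\tfrac34t)-\psi(t)$ lies in $[0,t]$. So the sum is at least $|V|\,T\psi(t)-2\rho$. ∎

Let $\ell=\Theta(\log\kappa)$ be the least integer with $\tau:=2(1-\delta/4)^\ell\le1/(4\kappa)$. Put $H=|V|^\ell$ and $k=\ell H$.

For $1\le j\le\ell$, introduce variables $x_j(Q,\alpha)$ with $Q\in V^\ell$ and $\alpha\in[7]^j$. Set $x_0(Q)=1$. For each $j$, each choice of the coordinates of $Q$ other than $Q_j$, and each $\alpha'\in[7]^{j-1}$, impose one unit. In it, $v=Q_j$ varies, the inputs are $x_{j-1}(Q,\alpha')$, and the variables are $x_j(Q,(\alpha',\alpha_j))$.

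The resulting system $Ax=b$ has polynomial size for fixed $\kappa$. Each row and column of $A$ has $O(1)$ nonzero entries, all $\pm1$, so $\|A\|=O(1)$. The vector $b$ has $H$ nonzero entries. For a suitable integer $w=\Theta(\sqrt\kappa)$, the objective
$$f(x)=w^2\|Ax-b\|_2^2+\|x\|_2^2$$
has condition number at most $\kappa$.

Given a satisfying assignment, let $x_j(Q,\alpha)$ indicate that $\alpha$ lists its restrictions to $Q_1,\dots,Q_j$. Then $Ax=b$ and $\|x\|_0=f(x)=k$.

In the NO case, take $\psi(t)=\min(t,\tau)$. Apply Lemma 8 with $T^{\ell-j}\psi$ to the units at level $j$, and sum over all levels. This gives
$$H\,T^\ell\psi(1)\le\tau\|x\|_0+C\|Ax-b\|_1.$$
If $R$ is binomial with parameters $(\ell,\delta)$, then $T^\ell\psi(1)=\mathbb E\min(1,\tau(4/3)^R)$. Since $\mathbb E(3/4)^R=\tau/2$, Markov's inequality gives $T^\ell\psi(1)\ge1/2$.

So either $\|x\|_0\ge\kappa H$, in which case both conclusions of the theorem hold, or $\|Ax-b\|_1\ge H/(4C)$. The residual has $O(H+\|x\|_0)$ nonzero entries. In the second case, Cauchy–Schwarz therefore gives
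$$f(x)\,(H+\|x\|_0)\ge c_1\kappa H^2$$
for an absolute constant $c_1>0$. If $f(x)\le2k$, this yields $\|x\|_0\ge c_1\kappa k/(2\ell^2)-H$. Without that assumption, the AM–GM inequality yields $f(x)+\|x\|_0\ge(2\sqrt{c_1\kappa}-1)k/\ell$. Both conclusions follow for large $\kappa$. ∎

**Remark: the factor $\sqrt\kappa$ is attainable.** Let $f(x)=\|Bx-y\|_2^2$ with $\mu I\preceq B^\top B\preceq\kappa\mu I$. The perspective relaxation of the unconstrained problem (1) (compare [16]) minimizes the convex function
$$\Phi(x,z)=f(x)+\mu\sum_ix_i^2(1/z_i-1)+\lambda\sum_iz_i,\qquad z\in[0,1]^N.$$
Keep each coordinate $i$ independently with probability $\pi_i=\min(1,\sqrt\kappa z_i)$, and divide it by $\pi_i$. The expected value of (1) is at most
$$f(x)+\kappa\mu\sum_ix_i^2(1/\pi_i-1)+\lambda\sum_i\pi_i\le\sqrt\kappa\,\Phi(x,z).$$
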